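\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\rt}{\sqrt{\cdot\,}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Uniqueness for a Two-Phase Stefan Problem]{Uniqueness and Non-Uniqueness \\ for the Singular Two-Phase Stefan Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the physical solutions of the singular two-phase Stefan problem of Baker and Shkolnikov, in its McKean--Vlasov formulation. For arbitrary initial laws, we prove that they exist and cannot branch at a positive time. They are unique as soon as one phase has a small density at the initial interface, with no condition on the other phase. In particular, the one-phase supercooled Stefan problem has exactly one physical solution for every initial law. When the initial densities have limits $a$ and $b$ at the interface, we decide the uniqueness question for all $(a,b)$ outside of an explicit curve. Uniqueness holds if $\min(a,b)<\pi/4$ and fails if $a=b>\pi/4$.
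\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is a McKean--Vlasov system introduced by Baker and Shkolnikov \cite{BS}. Its data are constants $\alpha,\beta\ge0$ and random variables $X_{0-}\ge0$, $Y_{0-}\le0$. The unknown is a c\`adl\`ag function $\Lambda\!:[0,\infty)\to\R$, with the convention $\Lambda_{0-}=0$, such that
\begin{equation}\label{prob}
\begin{split}
&X_t=X_{0-}+B_t-\Lambda_t,\qquad \sigma=\inf\{t\ge0:\,X_t\le0\},\\
&Y_t=Y_{0-}+W_t-\Lambda_t,\qquad \tau=\inf\{t\ge0:\,Y_t\ge0\},\\
&\Lambda_t=\alpha\bP(\sigma\le t)-\beta\bP(\tau\le t).
\end{split}
\end{equation}
Here $B$ and $W$ are independent standard Brownian motions, independent of the initial values. The data enter only through the finite measures $\mu:=\alpha\,\mathrm{Law}(X_{0-})$ and $\nu:=\beta\,\mathrm{Law}(Y_{0-})$.

\medskip

The function $\Lambda$ is the interface between a supercooled liquid and a superheated solid. It is also the net loss in a model of two competing banking regions. It need not be monotone, and it may jump. Following \cite{BS}, we select the jump sizes by means of
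\begin{align*}
J^+_t&:=\inf\{x>0:\,\alpha\bP(\sigma\ge t,\,X_{t-}\in[0,x])<x\},\\
J^-_t&:=\inf\{y>0:\,\beta\bP(\tau\ge t,\,Y_{t-}\in[-y,0])<y\}.
\end{align*}

\begin{defn}
A solution of \eqref{prob} is \emph{physical} if, at every $t\ge0$, an upward jump has size $J_t^+$ and a downward jump has size $J_t^-$.
\end{defn}

The main theorem of \cite{BS} states that \emph{a physical solution exists if $\alpha,\beta>0$ and both $X_{0-}$ and $Y_{0-}$ are integrable and have no atom at $0$}. That paper notes that uniqueness fails when jumps in both directions are available, and it poses the problem of finding conditions on the data that ensure uniqueness. We are not aware of later work on this problem. The two-phase uniqueness theorem of \cite{GNS} concerns a different model, with surface tension.

\medskip

More is known in the one-phase case $\beta=0$, which goes back to \cite{DIRT}, \cite{NS}, \cite{HLS}. Existence holds for all initial laws (see \cite{CRS} for integrable ones and \cite{LS24} in general). Uniqueness has been proved for weak feedback \cite{LS20}, for bounded densities that change monotonicity finitely often on compacts \cite{DNS}, and for certain oscillating densities \cite{MS}. Mu\~noz \cite{Mun} showed that short-time uniqueness implies global uniqueness. Most recently, Blore and Hambly \cite{BH} proved uniqueness for bounded densities under the assumption that the minimal solution is continuous on some interval $(0,\veps)$. Uniqueness for general initial laws is listed as an open problem in \cite{CRS}, and the case of jumps accumulating at time $0$ is left open in \cite{BH}.

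\medskip

Our first theorem makes no regularity assumption on the data. It refers to the upper densities at the interface,
\[
\bar a:=\lim_{\delta\downarrow0}\,\sup_{I\subset[0,\delta]}\frac{\mu(I)}{|I|},\qquad
\bar b:=\lim_{\delta\downarrow0}\,\sup_{I\subset[-\delta,0]}\frac{\nu(I)}{|I|},
\]
where $I$ ranges over intervals of positive length. These numbers may be infinite.

\begin{thm}\label{thm:main}
There is a universal constant $\veps_0>0$ such that the following hold for all $\alpha,\beta\ge0$ and all laws of $X_{0-}\ge0$ and $Y_{0-}\le0$.
\begin{enumerate}[label=(\roman*)]
\item A physical solution of \eqref{prob} exists.
\item Two physical solutions that agree on $[0,t_0)$ for some $t_0>0$ agree on $[0,\infty)$.
\item If $\min(\bar a,\bar b)<\veps_0$, the physical solution is unique. In particular, for $\beta=0$ it is unique for every $\alpha$ and every law of $X_{0-}$.
\end{enumerate}
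\end{thm}

By (ii), uniqueness is decided at time zero. The second theorem determines the outcome when the densities have limits at the interface. With $\varphi$ and $\Phi$ the standard Gaussian density and distribution function, put
\[
h(\xi):=\frac{\varphi(\xi)}{\Phi(-\xi)},\qquad
\ell(\xi):=\frac{\Phi(-\xi)^2\big((1+\xi^2)\Phi(\xi)+\xi\varphi(\xi)\big)}{\varphi(\xi)^2}.
\]

\begin{thm}\label{thm:phase}
Suppose that, near the origin, $\mu$ and $\nu$ have densities with finite limits $a$ at $0+$ and $b$ at $0-$, respectively. Let $\Theta(\xi):=a\,h(\xi)-b\,h(-\xi)-\xi$.
\begin{enumerate}[label=(\roman*)]
\item If $\Theta'>0$ at some zero of $\Theta$, there are at least two physical solutions.
\item If $\Theta'<0$ at every zero of $\Theta$, or $\Theta$ has no zero, the physical solution is unique.
\item One of these cases occurs unless $(a,b)$ lies on the curve $\{(\ell(\xi),\ell(-\xi)):\xi\in\R\}$. Case (ii) occurs whenever $\min(a,b)<\pi/4$, and case (i) whenever $a=b>\pi/4$.
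\end{enumerate}
\end{thm}

\begin{rmk}
The zeros of $\Theta$ give the classical self-similar solutions $\xi\sqrt t$ for constant densities $a$ and $b$. The existence and uniqueness of self-similar solutions with negative latent heat were studied by Panov \cite{Pan}. What Theorem \ref{thm:phase} adds is that these zeros decide uniqueness among all physical solutions, for general data and for all time.
\end{rmk}

\begin{rmk}
The introduction of \cite{BS} allows for $J_t^+$ and $J_t^-$ to be both positive at a time $t>0$. Lemma \ref{lem:onephase} shows that this never happens. On the other hand, for $\pi/4<a=b<1$ uniqueness fails although no jump is available at time zero.
\end{rmk}

The proofs start from the observation that, in spite of the competition between the phases, \eqref{prob} is a fixed point problem for a monotone map. As in the one-phase works \cite{CRS}, \cite{LS24}, \cite{BH}, we can therefore compare a physical solution with a least fixed point. The comparison has two ingredients. First, a primitive of the enthalpy solves the heat equation with a point sink of constant strength at the interface, and physicality says precisely that its jumps are non-negative. This leads to an $L^1$ estimate based on Kato's inequality \cite{Kat}, which already settles the one-phase case. Second, the feedback through the other phase is controlled by a product bound for subcaloric functions with disjoint supports. This bound is in the spirit of the monotonicity formulas of \cite{ACF}, \cite{Caf}, but we obtain it from the Pr\'ekopa--Leindler inequality.

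\medskip

Section \ref{sec:weak} contains the weak formulation and the existence proof. Section \ref{sec:short} gives short-time estimates. Theorem \ref{thm:main} is completed in Section \ref{sec:unique}, and Theorem \ref{thm:phase} is proved in Section \ref{sec:phase}. Section \ref{sec:conc} lists consequences and the questions we leave open.

\medskip

We write $p_t$ and $P_t$ for the Brownian transition density and semigroup, and $\xi\rt$ for the function $t\mapsto\xi\sqrt t$. The symbol $\Delta$ denotes a jump in time, and a superscript $\mathrm c$ the continuous part of a function of bounded variation. A subscript $t$ is always a time argument. The letter $K$ stands for a finite constant that may change from line to line.

\section{Weak Formulation and Existence}\label{sec:weak}

We work in a fixed frame. Given a c\`adl\`ag boundary $\gamma$ with $\gamma_{0-}=0$, an \emph{$X$--particle} is a Brownian path started under $\mu$ and absorbed when it is first at or below $\gamma$. A \emph{$Y$--particle} is started under $\nu$ and absorbed when it is first at or above $\gamma$. The masses absorbed by time $t$ are
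\begin{equation}\label{AC}
A^\gamma_t=\E\,\mu\Big(\big[0,\sup_{r\le t}(\gamma_r-B_r)\big]\Big),\qquad
C^\gamma_t=\E\,\nu\Big(\big[-\sup_{r\le t}(W_r-\gamma_r),0\big]\Big).
\end{equation}
The surviving particles form measures $u_t^\gamma$ and $v_t^\gamma$. For $t>0$ these have densities, denoted by the same symbols and bounded by $(\alpha+\beta)/\sqrt{2\pi t}$. The solutions of \eqref{prob} are the fixed points of
\[
\Gamma(\gamma):=A^\gamma-C^\gamma,
\]
and \eqref{AC} shows that $\gamma\le\gamma'$ on $[0,t]$ implies $\Gamma(\gamma)_t\le\Gamma(\gamma')_t$.

\medskip

We use three invariances of the class of (physical) solutions. The reflection $x\mapsto-x$ exchanges the phases. Brownian scaling replaces $\Lambda$ by $s^{-1/2}\Lambda_{s\cdot}$ and $\mu$ by $s^{-1/2}\mu(\sqrt s\,\cdot)$, and likewise for $\nu$; it leaves the values of densities unchanged. Finally, by the Markov property, a solution can be restarted at $t-$ or at $t$, with the surviving measures, recentered at the interface, as new data.

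\subsection{The Integrated Enthalpy}

For a solution $\Lambda$ we omit superscripts and set
\begin{equation}\label{M}
M_t(x):=-\beta+(v_t-u_t)((-\infty,x])+(x-\Lambda_t)_+
=\begin{cases}-C_t-v_t((x,\Lambda_t]),&x<\Lambda_t,\\ x-A_t-u_t([\Lambda_t,x]),&x>\Lambda_t.\end{cases}
\end{equation}
This includes $t=0-$, with $u_{0-}=\mu$ and $v_{0-}=\nu$.

\begin{lem}\label{lem:weak}
For every solution, every $\chi\in C_c^\infty(\R)$, and $0-\le t'<t$,
\begin{equation}\label{weak}
\langle M_t-M_{t'},\chi\rangle=\frac12\int_{t'}^t\big(\langle M_r,\chi''\rangle-\chi(\Lambda_r)\big)\,\dd r+\sum_{t'<r\le t}\langle\Delta M_r,\chi\rangle.
\end{equation}
Up to a null set, $\Delta M_r$ vanishes outside of the interval between $\Lambda_{r-}$ and $\Lambda_r$. On that interval,
\begin{equation}\label{jumpM}
\Delta M_r(x)=\begin{cases}u_{r-}([\Lambda_{r-},x])-(x-\Lambda_{r-})&\text{if }\Delta\Lambda_r>0,\\ v_{r-}([x,\Lambda_{r-}])-(\Lambda_{r-}-x)&\text{if }\Delta\Lambda_r<0.\end{cases}
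\end{equation}
\end{lem}

\noindent\textbf{Proof.} An upward jump absorbs no $Y$--mass, and it absorbs the $X$--mass in $[\Lambda_{r-},\Lambda_r]$, which must therefore equal $\Delta\Lambda_r$. Together with the symmetric statement, this gives the claims on $\Delta M_r$, as well as $|\Delta M_r|\le|\Delta\Lambda_r|$.

Next, with $\Upsilon(x):=\int_x^\infty\chi$,
\[
\langle M_r,\chi\rangle=-\beta\int\chi+\langle v_r-u_r,\Upsilon\rangle+\int_{\Lambda_r}^\infty\Upsilon.
\]
At continuity times of $\Lambda$, particles are absorbed exactly at $\Lambda_r$. By It\^o's formula, the continuous part of $\dd\langle M_r,\chi\rangle$ is thus
\[
\tfrac12\langle v_r-u_r,\Upsilon''\rangle\,\dd r+\Upsilon(\Lambda_r)\,(\dd A^{\mathrm c}_r-\dd C^{\mathrm c}_r-\dd\Lambda^{\mathrm c}_r).
\]
The last term vanishes. Since $v_r-u_r=\partial_xM_r-\ind_{(\Lambda_r,\infty)}$ and $\Upsilon''=-\chi'$, we have $\langle v_r-u_r,\Upsilon''\rangle=\langle M_r,\chi''\rangle-\chi(\Lambda_r)$. \qed

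\begin{lem}\label{lem:phys}
A solution is physical if and only if $\Delta M_t\ge0$ a.e., for all $t\ge0$.
\end{lem}

\noindent\textbf{Proof.} By \eqref{jumpM}, the condition says that no jump exceeds the corresponding $J_t^\pm$. It remains to see that no jump can be smaller. This is known from \cite[Proposition 1.2]{HLS} and \cite[proof of Theorem 4.1(iv)]{BS}, and we recall the argument.

Suppose that $0<\Delta\Lambda_t<J_t^+$, and restart just after the jump. For some $\delta>0$, the new data satisfy $\mu([0,x])\ge x$ for $x\le\delta$ and $\nu([-\delta,0])=0$, and $\Lambda_s\to0$ as $s\downarrow0$. Hence there is a $c_0>0$ such that, for small $s$, we have $C_s\le e^{-c_0/s}$ and
\[
A_s\ge\E[(\Lambda_s-B_s)_+\wedge\delta]\ge\Lambda_s+\E[(B_s-\Lambda_s)_+]-e^{-c_0/s}.
\]
So $\E[(B_s-\Lambda_s)_+]\le2e^{-c_0/s}$. But the left-hand side is at least $\sqrt s\,\Phi(-1-|\Lambda_s|/\sqrt s)=e^{-o(1/s)}$, a contradiction. \qed

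\medskip

In particular, a physical solution satisfies
\begin{equation}\label{entropy}
\langle M_t-M_{t'},\chi\rangle\ge-K(t-t')\qquad\text{for }0\le\chi\in C_c^\infty(\R),\quad 0-\le t'<t,
\end{equation}
where $K$ depends only on $\chi$ and on a bound for $\alpha+\beta$. Conversely, \eqref{entropy} implies physicality.

\subsection{Stability and Existence}

\begin{lem}\label{lem:stab}
Let $(\mu^n,\nu^n)\to(\mu,\nu)$ in total variation, where $\mu(\{0\})=\nu(\{0\})=0$, and let $\Lambda^n$ be a physical solution for $(\mu^n,\nu^n)$. Then a subsequence converges, outside of a countable set of times, to a physical solution for $(\mu,\nu)$.
\end{lem}

\noindent\textbf{Proof.} By Helly's theorem we may assume that $A^n\to A$ and $C^n\to C$ outside of a countable set $\calN$. Here $A$ and $C$ are non-decreasing and right-continuous, $A_{0-}=C_{0-}=0$, and $\calN$ consists of $0$ and their jump times. Put $\Lambda=A-C$.

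\medskip

\noindent\emph{Step 1: $A$ and $C$ have no common jump.} Suppose that both jump at $t$. Choose windows $(t_n',t_n'']$ shrinking to $t$ (with $t'_n=0-$ if $t=0$) over which the increments of $A^n$ and $C^n$ tend to $\Delta A_t$ and $\Delta C_t$. Let $x_n=\Lambda^n_{t_n'}$. As $\veps\downarrow0$, the mass within distance $2\veps$ of $x_n$ at time $t'_n$ becomes small, uniformly in large $n$. This follows from the density bound if $t>0$, and from the hypothesis if $t=0$. Moreover, the displacements of the particles during the window tend to $0$ in probability. Hence, for some $\veps>0$ and all large $n$, the boundary $\Lambda^n$ visits both $(x_n+\veps,\infty)$ and $(-\infty,x_n-\veps)$ during the window.

After a reflection and along a subsequence, these visits occur at times $t_1<t_2$, respectively. At time $t_1$ the $Y$--mass to the right of $x_n+\veps/4$ is $o(1)$. For $x\in[x_n+\veps/4,x_n+\veps/2]$, formula \eqref{M} gives
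\[
M^n_{t_1}(x)=-C^n_{t_1}-o(1),\qquad M^n_{t_2}(x)\le x-A^n_{t_1}=x-\Lambda^n_{t_1}-C^n_{t_1}\le-C^n_{t_1}-\frac\veps2.
\]
Since $x_n$ is bounded and $t_2-t_1\to0$, this contradicts \eqref{entropy}.

\medskip

\noindent\emph{Step 2: $\Lambda$ is a solution.} If $r_n\to r$, then Step 1 yields
\[
\limsup_n\Lambda^n_{r_n}\le A_r-C_{r-}\le\Lambda_{r-}\vee\Lambda_r.
\]
Therefore, for $t\notin\calN$, we have $\sup_{r\le t}(\Lambda^n_r-B_r)_+\to Z:=\sup_{r\le t}(\Lambda_r-B_r)_+$ almost surely.

We claim that $Z$ has no atom in $(0,\infty)$. For $\veps>0$, the supremum of $\Lambda-B$ over $[\veps,t]$ has a density, because $B_\veps$ is independent of the later increments. So the only possible atom is at $\Lambda_0$, when $\Lambda_0>0$. In that case $C_0=0$. For small $r'<r$ outside of $\calN$ and large $n$, we then have $\Lambda^n\ge A^n_{r'}-C^n_r\ge\Lambda_0/2$ on $[r',r]$. Letting $n\to\infty$ and $r'\downarrow0$, we get $C_r\le\beta\bP(\max_{[0,r]}W\ge\Lambda_0/2)=o(r)$. Thus $Z>\Lambda_0$ almost surely, which proves the claim.

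It follows that $A^n_t\to A^\Lambda_t$ and that $u^n_t\to u^\Lambda_t$ weakly. The same holds for the other phase. By right-continuity, $\Lambda=\Gamma(\Lambda)$ on $[0,\infty)$.

\medskip

\noindent\emph{Step 3: $\Lambda$ is physical.} By Step 2, $M^n_t\to M_t$ in the sense of distributions, for $t\notin\calN$ and for $t=0-$. So \eqref{entropy} passes to the limit at such times. This gives $\Delta M_t\ge0$ for all $t$, and Lemma \ref{lem:phys} applies. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:main}(i).} Suppose first that there are no atoms at $0$. The theorem of \cite{BS} quoted in the introduction applies to $\mu^n=\mu|_{[0,n]}+\frac1n\delta_1$ and $\nu^n=\nu|_{[-n,0]}+\frac1n\delta_{-1}$. Lemma \ref{lem:stab} concludes.

If there is an atom at $0$, we may assume that $\mu(\{0\})>0$. Then $J:=J_0^+>0$ and $\mu([0,J])=J$. Let $\Lambda_0=J$. The surviving measures, recentered at $J$, have no atoms at $0$, so they admit a physical solution. That solution does not jump at time $0$, because both of its thresholds $J_0^\pm$ vanish. Adding $J$ to it gives a physical solution for $(\mu,\nu)$. \qed

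\section{Short-Time Estimates}\label{sec:short}

When $\mu$ and $\nu$ are Lebesgue measures, $A^\gamma$ and $C^\gamma$ become $\Psi(\gamma)$ and $\Psi(-\gamma)$, where
\[
\Psi_t(\gamma):=\E\Big[\sup_{r\le t}(B_r+\gamma_r)_+\Big].
\]
This functional is convex and non-decreasing in $\gamma$.

\begin{lem}\label{lem:Psi}
\begin{enumerate}[label=(\alph*)]
\item We have $\Psi_t(\xi\rt)=h(\xi)\sqrt t$ for $\xi\in\R$, and $h(\xi)\le\xi+1$ for $\xi\ge0$.
\item If $R$ is non-negative and non-decreasing, then $\Psi(\gamma+R)-\Psi(\gamma)$ is non-decreasing and lies between $0$ and $R$.
\end{enumerate}
\end{lem}

\noindent\textbf{Proof.} (a) By scaling, $\Psi_t(\xi\rt)=m\sqrt t$ for some $m$. For $x>0$, the martingale $e^{-x-B_t-t/2}$ is bounded up to the finite time at which $x+B$ hits $\xi\rt$. Optional stopping and integration over $x$ give $1=m\int_0^\infty e^{-\xi s-s^2/2}\,\dd s=m/h(\xi)$. The bound follows from $\E[\max_{[0,1]}B]\le1$.

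(b) Let $Z$ and $Z'$ be the running suprema of $(B+\gamma)_+$ and $(B+\gamma+R)_+$. Clearly $0\le Z'-Z\le R$. For $t<s$,
\[
Z'_s-Z'_t=\Big(\sup_{(t,s]}(B+\gamma+R)-Z_t'\Big)_+\ge\Big(\sup_{(t,s]}(B+\gamma)-Z_t\Big)_+=Z_s-Z_t.\qquad\qed
\]

\begin{lem}\label{lem:dom}
Let $\bar b<\theta<\infty$. There are $\delta,T_0>0$ such that $\nu$ has a density at most $\theta$ on $[-2\delta,0]$ and, for all boundaries $-\delta\le\gamma\le\gamma'$, we have on $[0,T_0]$
\[
\dd C^\gamma\le\theta\,\dd\Psi(-\gamma)\qquad\text{and}\qquad C^\gamma-C^{\gamma'}\le\theta\,\big(\Psi(-\gamma)-\Psi(-\gamma')\big).
\]
The first inequality is between measures, and includes their atoms at $0$.
\end{lem}

\noindent\textbf{Proof.} Take $\theta'\in(\bar b,\theta)$ and $\delta$ such that $\nu$ has a density at most $\theta'$ on $[-2\delta,0]$. The particles started to the left of $-2\delta$ first reach $-\delta$ with a time density of at most
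\[
\beta\sup_{d\ge\delta}\frac{d\,e^{-d^2/(2t)}}{\sqrt{2\pi t^3}}\le\frac{\theta-\theta'}{\sqrt{2\pi t}},\qquad t\le T_0,
\]
if $T_0$ is small. The right-hand side is the first passage density for the initial measure $(\theta-\theta')\,\dd y$ on $(-\infty,-\delta)$.

Both left-hand sides in the lemma are masses of events that require a visit to $[-\delta,\infty)$ by time $T_0$, and that depend only on the time of the first visit and on the path from then on. By the strong Markov property, these masses can only increase when $\nu$ is replaced by $\theta\,\dd y$ on $(-\infty,0]$. \qed

\medskip

For $\theta\in(0,1)$ we set $c:=\theta/(1-\theta)$. Let $\calG_T$ be the set of right-continuous functions $\gamma$ on $[0,T]$ for which $\gamma+c\rt$ is non-negative and non-decreasing. Such functions have no downward jumps.

\begin{lem}\label{lem:class}
Let $\bar b<\theta<1$. For all small $T$, the map $\Gamma$ sends $\calG_T$ into itself. Every physical solution belongs to $\calG_T$ for some $T>0$.
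\end{lem}

\noindent\textbf{Proof.} Let $T\le T_0$ and $\gamma\ge-\delta$ on $[0,T]$. Suppose that $\gamma+R\in\calG_T$, with $R$ non-negative and non-decreasing. Lemmas \ref{lem:dom} and \ref{lem:Psi} and the identity $\theta(c+1)=c$ give
\begin{equation}\label{flux}
\dd C^\gamma\le\theta\,\dd\Psi(-\gamma)\le\theta\,\dd\Psi(c\rt+R)\le c\,\dd\sqrt t+\theta\,\dd R',
\end{equation}
where $R':=\Psi(c\rt+R)-\Psi(c\rt)$ is non-decreasing and $0\le R'\le R$. Taking $R=0$ proves the first claim, provided that $c\sqrt T\le\delta$.

A physical solution has $J_0^-=0$, so $\Lambda_0\ge0$ and $\Lambda\ge-\delta$ on some $[0,T]$. Apply \eqref{flux} with $\gamma=\Lambda$ and $\dd R=(\dd C-c\,\dd\sqrt t)_+$. We obtain $R_T\le\theta R'_T\le\theta R_T$, and hence $R=0$. \qed

\section{Uniqueness Near a Dilute Phase}\label{sec:unique}

In this section $\theta\in(0,1)$ is fixed, $c=\theta/(1-\theta)$, and $\kappa:=2c+2$. Until the end of Subsection \ref{sub:local}, the constants $K$ depend on $\theta$ only.

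\subsection{Two Inequalities}

The first lemma bounds the region between two ordered solutions in terms of the difference between their $Y$--phases. Nothing is assumed about $\mu$.

\begin{lem}\label{lem:kato}
Let $L\le U$ be solutions on $[0,1]$ that belong to $\calG_1$, with $U$ physical. Let $w:=v^U-v^L\ge0$ and $\eta>0$. Suppose that $w_t\le\eta$ and $\int w_t\le\eta$ for all $t\in(0,1)$. Then there is a function $F\ge0$ on $[0,1)\times\R$ such that $F_t(x)=0$ for $x\le L_t$, $F_0(x)\le3\eta x_+$, and, for $0\le t'<t<1$,
\begin{equation}\label{kato}
F_t\le P_{t-t'}F_{t'}+\int_{t'}^tP_{t-r}\Big[\eta\Big(\frac12+\frac{3c}{2\sqrt r}\Big)\ind_{(L_r,\infty)}-\frac12\ind_{(L_r,U_r)}\Big]\,\dd r.
\end{equation}
\end{lem}

\noindent\textbf{Proof.} Let $D:=M^L-M^U$. This function is bounded, and it is Lipschitz in $x$ for $t>0$. For $t>0$ and $x\le L_t$ we have $D_t(x)=-\int_{-\infty}^xw_t\in[-\eta,0]$. Fix a smooth, convex, non-decreasing $S\ge0$ with $S(z)=z+3\eta$ for $z\ge-2\eta$, so that $0\le S'\le1$. Set
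\[
\psi:=S(D),\qquad F_t(x):=\int_{L_t}^{x\vee L_t}\psi_t(y)\,\dd y.
\]
Then, for $t>0$,
\begin{equation}\label{left}
S'(D_t)=1,\quad 0\le\psi_t\le3\eta,\quad\partial_y\psi_t\ge-\eta\qquad\text{on }(-\infty,L_t].
\end{equation}
We have $\Delta M^U_t\ge0$ by Lemma \ref{lem:phys}, while $\Delta M^L_t$ is supported in $[L_{t-},L_t]$. Hence
\begin{equation}\label{jumppsi}
\Delta\psi_t\le0\qquad\text{a.e.\ outside of }[L_{t-},L_t].
\end{equation}
Since $D_{0-}=0$, the same reasoning gives $D_0\le0$ a.e.\ on $(L_0,\infty)$. Thus $F_0(x)\le3\eta x_+$. Also, $D_{t'}\to D_0$ a.e.\ as $t'\downarrow0$, so it suffices to prove \eqref{kato} for $t'>0$.

\medskip

Fix $x\in\R$ and $\iota,\veps>0$, and let $\Pi_r(y):=\Phi\big((x-y)/\sqrt{t+\iota-r}\big)$. This function is decreasing in $y$ and solves $\partial_r\Pi+\frac12\partial_{yy}\Pi=0$. Take a smooth non-decreasing $\zeta$ that equals $0$ on $(-\infty,-2\veps]$ and $1$ on $[-\veps,\infty)$. Below, $\zeta$ and its derivatives are evaluated at $y-L_r$. We claim that $I_r:=\int\psi_r\Pi_r\zeta\,\dd y$ satisfies
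\begin{equation}\label{I}
\begin{split}
I_t-I_{t'}\le{}&\frac12\int_{t'}^t\big(\Pi_r(U_r)-\Pi_r(L_r)\big)\,\dd r
+\int_{t'}^t\!\int\psi_r\Big(\partial_y\Pi_r\,\zeta'+\frac12\Pi_r\zeta''\Big)\,\dd y\,\dd r\\
&-\int_{t'}^t\!\int\psi_r\Pi_r\zeta'\,\dd y\,\dd L^{\mathrm c}_r+\sum_{t'<r\le t}\Delta I_r.
\end{split}
\end{equation}

To see this, let $D^n$ be the convolution of $D$ in space with a symmetric mollifier $\vartheta_n$. By \eqref{weak}, $r\mapsto D^n_r(y)$ has bounded variation, and its continuous part has the derivative
\[
\tfrac12\big(\partial_{yy}D_r^n(y)-\vartheta_n(y-L_r)+\vartheta_n(y-U_r)\big).
\]
Apply the chain rule to $\int S(D^n_r)\Pi_r\zeta\,\dd y$, use $S'(D^n)\,\partial_{yy}D^n\le\partial_{yy}S(D^n)$, and integrate by parts twice. Then let $n\to\infty$. The two mollifier terms converge to
\[
-\tfrac12S'(D_r(L_r))\,\Pi_r(L_r)+\tfrac12S'(D_r(U_r))\,\Pi_r(U_r)\le\tfrac12\big(\Pi_r(U_r)-\Pi_r(L_r)\big),
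\]
by \eqref{left} and $S'\le1$. The jumps are dominated by a multiple of the summable quantity $\Delta L_r+\Delta U_r$, so their sum converges as well. This proves \eqref{I}.

\medskip

We now estimate the last three terms of \eqref{I}. The support of $\zeta'$ lies to the left of $L_r$, where \eqref{left} applies. Therefore
\[
\int\psi_r\Big(\partial_y\Pi_r\,\zeta'+\frac12\Pi_r\zeta''\Big)\dd y=\frac12\int(\psi_r\,\partial_y\Pi_r-\Pi_r\,\partial_y\psi_r)\,\zeta'\,\dd y\le\frac\eta2\int\Pi_r\zeta'\,\dd y.
\]
Since $-\dd L^{\mathrm c}_r\le c\,\dd\sqrt r$, the third term is at most $\int_{t'}^t\frac{3\eta c}{2\sqrt r}\int\Pi_r\zeta'\,\dd y\,\dd r$. Finally, \eqref{jumppsi} and $\zeta(y-L_r)\le\zeta(y-L_{r-})$ give
\[
\Delta I_r\le\int_{L_{r-}}^{L_r}\psi_r\,\zeta\,\dd y\le3\eta\min(2\veps,\Delta L_r).
\]
The sum of these bounds tends to $0$ with $\veps$. Moreover, as $\veps\downarrow0$, we have $I_r\to P_{t+\iota-r}F_r(x)$ and $\int\Pi_r\zeta'\,\dd y\to\Pi_r(L_r)$. Since $\Pi_r(y)=P_{t+\iota-r}\ind_{(y,\infty)}(x)$, letting $\veps\downarrow0$ and then $\iota\downarrow0$ yields \eqref{kato}. \qed

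\medskip

The second lemma says that two subcaloric functions living on opposite sides of a curve have a product that vanishes quadratically. We use the Pr\'ekopa--Leindler inequality \cite[Theorem 7.1]{Gar}: if non-negative integrable functions on $\R$ satisfy $f_1(x)f_2(y)\le f_3(\frac{x+y}2)^2$ for all $x,y$, then $\int f_1\int f_2\le(\int f_3)^2$.

\begin{lem}\label{lem:product}
Let $f,g\ge0$ be measurable functions on $[\frac12,1)\times\R$ with $f_t\le P_{t-t'}f_{t'}$ and $g_t\le P_{t-t'}g_{t'}$ for $t'<t$. Suppose that $f_t(x)g_t(y)=0$ whenever $x\le y$, and that $f_{1/2}(x)\le e^{\kappa x}$ and $g_{1/2}(y)\le e^{-(\kappa+2)y}$. Then
\[
f_t(x)\,g_t(y)\le K(x-y)^2\,e^{\kappa x-(\kappa+2)y},\qquad t\in[\tfrac34,1).
\]
\end{lem}

\noindent\textbf{Proof.} Put $\tilde f_t(x)=e^{x+t/2}f_t(x+t)$ and $\tilde g_t(y)=e^{y+t/2}g_t(y+t)$. By the Cameron--Martin formula, these functions satisfy the same mean value inequalities. Their product still vanishes for $x\le y$.

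Fix $t$ and $n$. Let $s=(t-\frac12)2^{-n}$ and $t_j=\frac12+js$, and define
\[
\omega_0(z)=Ke^{(\kappa+1)z}\ind_{\{z>0\}},\qquad\omega_{j+1}=\ind_{(0,\infty)}P_s\omega_j.
\]
We claim that $\tilde f_{t_j}(x)\tilde g_{t_j}(y)\le\omega_j(\frac{x-y}2)^2$. This holds for $j=0$ with a suitable $K$. If it holds for $j$, then the log-concavity of $p_s$ gives
\[
\tilde f_{t_j}(x+x')p_s(x')\cdot\tilde g_{t_j}(y-y')p_s(y')\le\Big[\omega_j\Big(\frac{x-y}2+\frac{x'+y'}2\Big)\,p_s\Big(\frac{x'+y'}2\Big)\Big]^2.
\]
The Pr\'ekopa--Leindler inequality in $(x',y')$ gives the claim for $j+1$.

Now let $n\to\infty$. For $z=\frac{x-y}2>0$, we obtain
\[
\big(\tilde f_t(x)\tilde g_t(y)\big)^{1/2}\le K\,\E\Big[e^{(\kappa+1)(z+B_{t-1/2})};\ \min_{[0,t-1/2]}(z+B)\ge0\Big]\le Kz\,e^{(\kappa+1)z},
\]
by the reflection principle and $t-\frac12\in[\frac14,\frac12]$. Undoing the transformation gives the result. \qed

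\subsection{Local Uniqueness}\label{sub:local}

\begin{prop}\label{prop:local}
For every $\theta\in(0,1)$ there is an $\veps(\theta)>0$ with the following property. Let $\bar b<\theta$ and $\rho\ge-c$. Suppose that $\bar b\,e^{-\rho}<\veps(\theta)$ and that $\Gamma(\rho\rt)\ge\rho\rt$ near time $0$. Then any two physical solutions which lie above $\rho\rt$ near time $0$ agree near time $0$.
\end{prop}

\noindent\textbf{Proof.} Pick $b_1>\bar b$ with $b_1e^{-\rho}<\veps(\theta)$; the value of $\veps(\theta)$ is fixed in Step 4. Take $T$ so small that both solutions belong to $\calG^\rho:=\{\gamma\in\calG_T:\gamma\ge\rho\rt\}$, that $\Gamma$ maps $\calG^\rho$ into itself, that $c\sqrt T\le\delta$, and that
\begin{equation}\label{moment}
s^{-1/2}\int e^{(\kappa+2)y/\sqrt s}\,\nu(\dd y)\le b_1,\qquad 0<s\le T.
\end{equation}
This is possible by Lemmas \ref{lem:dom} and \ref{lem:class}, the monotonicity of $\Gamma$, and the definition of $\bar b$.

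Let $L$ be the pointwise infimum of all $\gamma\in\calG^\rho$ with $\Gamma(\gamma)\le\gamma$. An infimum of non-decreasing right-continuous functions is again of this type, so $L\in\calG^\rho$. By monotonicity $\Gamma(L)\le L$. Hence $\Gamma(\Gamma(L))\le\Gamma(L)$, and so $\Gamma(L)=L$. Let $U$ be either of the two physical solutions. Then $L\le U$, and it suffices to show that $L=U$ on $[0,T)$. We write $w=v^U-v^L$.

\medskip

\noindent\emph{Step 1: Reduction to the boundary.} For $\gamma\in\calG_T$ we use the following version of the density. Let $v_t^\gamma(y)$ be the $\nu(\dd y')$--integral of $p_t(y-y')$ times the probability that the Brownian bridge from $(0,y')$ to $(t,y)$ is strictly below $\gamma_{r-}$ at all times $r\in(0,t]$. Then $v^\gamma_t(y)=0$ for $y\ge\gamma_{t-}$, and $v^\gamma_t\le P_{t-t'}v^\gamma_{t'}$. Given $(t,y)$, let
\[
\varsigma^\gamma:=\inf\{r\in[0,t):\,y+B_r\ge\gamma_{(t-r)-}\}\wedge t.
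\]
Time reversal of the bridge and the strong Markov property give
\begin{equation}\label{back}
v^\gamma_t(y)=\E\big[v^\gamma_{t-\varsigma}(y+B_\varsigma)\big]\qquad\text{for stopping times }\varsigma\le\varsigma^\gamma\wedge(t-t'),\quad t'\in(0,t).
\end{equation}

Define
\[
k:=\sup\{v^U_s(y):\,0<s\le T,\ y\ge L_{s-}\}.
\]
This is finite, because $\nu*p_s$ is bounded on $[-\delta,\infty)$ uniformly in $s$. Apply \eqref{back} to both $L$ and $U$, with $\varsigma=\varsigma^L\wedge(t-t')$. We get $w_t(y)\le k+P_{t-t'}w_{t'}(y)$. Since $\int w_{t'}\le C^L_{t'}\to0$ as $t'\downarrow0$, it follows that $w\le k$ everywhere.

Suppose that $k>0$. Fix $s\in(0,T]$ and $y_0\ge L_{s-}$, and rescale so that $s=1$. The number $k$ is unchanged, and $y_0\ge\rho\ge-c$. From \eqref{moment} and $p_t(z)\le Ke^{-(\kappa+2)z}$ for $t\in[\frac12,1]$, we get
\begin{equation}\label{tail}
v^L_t(y)\le v^U_t(y)\le Kb_1e^{-(\kappa+2)y},\qquad t\in[\tfrac12,1].
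\end{equation}

\medskip

\noindent\emph{Step 2: The mass of $w$.} On $[0,1)$ the boundary $L$ takes values in $[-c,y_0+c]$. Let $\chi$ be a smooth function with values in $[0,1]$ that vanishes on this interval, equals $1$ at distance at least $1$ from it, and satisfies $\int|\chi''|\le K$. As $L$ has no downward jumps, $\chi$ vanishes at the point where a $Y$--particle is absorbed by $L$. It\^o's formula between the absorption times for $L$ and for $U$ gives
\[
\int\chi w_t\le\frac12\int_0^t\!\int\chi''w_r\,\dd y\,\dd r\le Kk,\qquad t<1.
\]
In addition, $\int(1-\chi)w_t\le k(y_0+2c+2)$. So Lemma \ref{lem:kato} applies with
\[
\eta:=Kk\,e^{y_0}.
\]

\medskip

\noindent\emph{Step 3: A subcaloric function to the right of $L$.} Let $G_t(x):=(e^{\kappa(x-L_t)}-1)_+$. On $[\frac12,1)$ the function $L_t+ct$ is non-decreasing, and $\kappa^2/2-c\kappa\ge1$. The It\^o--Tanaka formula along $x+B_r-L_{t-r}$ therefore gives
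\[
G_t\le P_{t-t'}G_{t'}-\int_{t'}^tP_{t-r}\ind_{(L_r,\infty)}\,\dd r,\qquad\tfrac12\le t'<t<1.
\]
With $F$ from Lemma \ref{lem:kato}, put $f:=F+\eta(1+3c)G\ge0$. This function vanishes for $x\le L_t$, and
\begin{equation}\label{f}
f_t\le P_{t-t'}f_{t'}-\frac12\int_{t'}^tP_{t-r}\ind_{(L_r,U_r)}\,\dd r,\qquad\tfrac12\le t'<t<1.
\end{equation}
By \eqref{kato} with $t'=0$ we have $F_{1/2}(x)\le K\eta(1+x_+)$. As $L\ge-c$, it follows that $f_{1/2}(x)\le K\eta e^{\kappa x}$. We apply Lemma \ref{lem:product} to multiples of $f$ and $v^L$, using \eqref{tail}. Evaluating the result at $(y_0+B_r,y_0+W_r)$ and taking expectations gives
\begin{equation}\label{acf}
P_rf_{1-r}(y_0)\cdot P_rv^L_{1-r}(y_0)\le Kb_1\eta\,r\,e^{-2y_0},\qquad 0<r\le\tfrac14.
\end{equation}

\medskip

\noindent\emph{Step 4: Contraction.} Let $q:=\Phi(-c)/2$. With $\varsigma^U$ taken at the point $(1,y_0)$, set
\[
r:=\inf\{r'\ge0:\,\bP(\varsigma^U\le r')\ge q\}\wedge\tfrac14.
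\]
If $r=0$, then $y_0\ge U_{1-}$ and $v^U_1(y_0)=0$. So let $r>0$. For $0<r'<r$ we have $L_{1-r'}\le y_0+c\sqrt{r'}$, and hence
\[
\bP(L_{1-r'}<y_0+B_{r'}<U_{1-r'})\ge\bP(B_{r'}>c\sqrt{r'})-\bP(\varsigma^U\le r')\ge q.
\]
Take $t'=1-r$ and $t\uparrow1$ in \eqref{f}. Since $f\ge0$, we obtain
\begin{equation}\label{nondeg}
P_rf_{1-r}(y_0)\ge qr/2.
\end{equation}

If $r<\frac14$, then $\bP(\varsigma^U\le r)\ge q$. Using \eqref{back} and $v^U\le k+v^L$, and then \eqref{acf} and \eqref{nondeg}, we find
\[
v^U_1(y_0)\le k\,\bP(\varsigma^U>r)+P_rv^L_{1-r}(y_0)\le(1-q)k+Kb_1\eta\,e^{-2y_0}.
\]
If $r=\frac14$, then \eqref{nondeg} gives $q/8\le P_{1/2}f_{1/2}(y_0)\le K\eta e^{\kappa y_0}$. Together with \eqref{tail}, this yields $v^U_1(y_0)\le Kb_1\eta\,e^{-2y_0}$.

In all cases $v^U_1(y_0)\le(1-q+Kb_1e^{-\rho})k$. Taking the supremum over $(s,y_0)$, we get $k\le(1-q+Kb_1e^{-\rho})k$. With $\veps(\theta):=q/K$ this is a contradiction. Thus $k=0$.

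\medskip

\noindent\emph{Step 5: Conclusion.} Now $w=0$. After rescaling $T$ to $1$, Lemma \ref{lem:kato} applies with every $\eta>0$. Letting $\eta\downarrow0$ in \eqref{kato} with $t'=0$ gives $\int_0^tP_{t-r}\ind_{(L_r,U_r)}\,\dd r=0$ for all $t<1$. Hence $L=U$ almost everywhere, and everywhere on $[0,1)$ by right-continuity. \qed

\begin{rmk}
If $\beta=0$, then $w=0$ from the outset, and Steps 1--4 and Lemma \ref{lem:product} are not needed.
\end{rmk}

\subsection{Global Uniqueness}

\begin{lem}\label{lem:onephase}
Restart any solution at $t-$, where $t>0$. The new data satisfy $\min(\bar a,\bar b)=0$. In particular, $\min(J_t^+,J_t^-)=0$.
\end{lem}

\noindent\textbf{Proof.} A surviving $X$--particle and a surviving $Y$--particle cannot have crossed each other during $[t/2,t)$. The densities at time $t/2$ are bounded. By time reversal, for a.e.\ $(x,y)$ with $y<\Lambda_{t-}<x$,
\[
u_{t-}(x)\,v_{t-}(y)\le K\,\bP\big(x+B_r\ge y+W_r\text{ for all }r\le t/2\big)\le K(x-y),
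\]
where $K$ depends on $\alpha$, $\beta$ and $t$. If $\bar a>0$, then $u_{t-}>\bar a/2$ on a set of positive measure in every right neighborhood of $\Lambda_{t-}$. By Fubini's theorem, $v_{t-}(y)\le2K(\Lambda_{t-}-y)/\bar a$ for a.e.\ $y<\Lambda_{t-}$. So $\bar b=0$. \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm:main}(ii), (iii).} Take $\theta=\frac12$, so that $c=1$, and $\rho=-1$. Let $\veps_0:=\min(\frac12,\veps(\frac12)/e)$. If $\bar b<\veps_0$, Lemma \ref{lem:class} shows that $\Gamma(-\rt)$ and all physical solutions lie above $-\rt$ near time $0$. By Proposition \ref{prop:local} and reflection, any two physical solutions agree near time $0$ whenever $\min(\bar a,\bar b)<\veps_0$.

For (ii), suppose that $[0,t)$ is the largest interval of this form on which the two solutions agree, with $0<t<\infty$. Restarted at $t-$, they are physical solutions with the same data. By Lemma \ref{lem:onephase} and the previous paragraph, they agree on some $[t,t+T)$, a contradiction. Item (iii) follows from (i), (ii) and the previous paragraph. \qed

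\section{The Phase Diagram}\label{sec:phase}

Under the assumptions of Theorem \ref{thm:phase}, we have $\bar a=a$ and $\bar b=b$. Formula \eqref{AC}, Brownian scaling, dominated convergence and Lemma \ref{lem:Psi}(a) give
\begin{equation}\label{blowup}
\lim_{t\downarrow0}\frac{\Gamma(\xi\rt)_t}{\sqrt t}=a\,h(\xi)-b\,h(-\xi)=\xi+\Theta(\xi),\qquad\xi\in\R.
\end{equation}

\noindent\textbf{Proof of Theorem \ref{thm:phase}.} We treat the three items in turn.

\medskip

\noindent\textbf{Proof of (i).} There are $\xi_1<\xi_2$ with $\Theta(\xi_1)<0<\Theta(\xi_2)$. We construct a physical solution that lies above $\gamma:=\xi_2\rt$ near time $0$. By reflection, there is then another one below $\xi_1\rt$.

By \eqref{blowup}, $\Gamma(\gamma)>\gamma$ on some interval $(0,T]$. The proof of Theorem \ref{thm:main}(i) provides a physical solution $\Lambda^n$ for $(\mu+\frac1n\delta_0,\nu)$ with $\Lambda^n_0>0$. Suppose that the first time $t>0$ with $\Lambda^n_t\le\gamma_t$ is at most $T$. Then $A^n_{t-}\ge A^\gamma_t$ and $C^n_{t-}\le C_t^\gamma$, so $d:=\Lambda^n_{t-}-\gamma_t>0$. Thus $\Lambda^n$ jumps down by at least $d$, and physicality gives $v^n_{t-}([\gamma_t,\Lambda^n_{t-}])\ge d$.

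The particles in this interval, as well as those absorbed before $t$, have all met $\gamma$ by time $t$. Hence $C^n_{t-}+d\le C^\gamma_t$, and
\[
\gamma_t=A^n_{t-}-C^n_{t-}-d\ge\Gamma(\gamma)_t>\gamma_t.
\]
This contradiction shows that $\Lambda^n\ge\gamma$ on $[0,T]$. Lemma \ref{lem:stab} gives the desired solution.

\medskip

\noindent\textbf{Proof of (ii).} By Theorem \ref{thm:main}(i) and (ii), it suffices to show that any two physical solutions agree near time $0$. We begin with two observations.

First, as $\xi\to+\infty$, we have $h(\xi)-\xi\sim1/\xi$, while $h(-\xi)$ decays faster than any power. So $a\ge1$ forces $\Theta>0$ near $+\infty$, and $b\ge1$ forces $\Theta<0$ near $-\infty$.

Second, let $b<1$ and let $\Lambda$ be physical. Then $\underline\xi:=\liminf_{t\downarrow0}\Lambda_t/\sqrt t>-\infty$ by Lemma \ref{lem:class}. For $\xi<\underline\xi$, we have $\Lambda=\Gamma(\Lambda)\ge\Gamma(\xi\rt)$ near time $0$, and so $\underline\xi\ge\xi+\Theta(\xi)$ by \eqref{blowup}. Therefore
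\begin{equation}\label{liminf}
\underline\xi=+\infty\qquad\text{or}\qquad\Theta(\underline\xi)\le0.
\end{equation}
The hypothesis of (ii) allows at most one zero of $\Theta$.

\medskip

\noindent\emph{No zero.} After a reflection $\Theta>0$, so $b<1$. By \eqref{liminf}, every physical solution satisfies $\Lambda_t/\sqrt t\to+\infty$ as $t\downarrow0$. Fix $\theta\in(b,1)$ and $\rho>0$ with $be^{-\rho}<\veps(\theta)$. By \eqref{blowup}, $\Gamma(\rho\rt)\ge\rho\rt$ near time $0$. Proposition \ref{prop:local} applies.

\medskip

\noindent\emph{One zero $\xi$.} Here $\Theta$ is positive to the left of $\xi$ and negative to the right, so $a,b<1$. By \eqref{liminf} and its reflection, $\Lambda_t/\sqrt t\to\xi$ for every physical solution. We finish with a weighted version of the contraction argument of \cite{LS20}.

Since $\Theta'(\xi)<0$, there are $\theta_a>a$ and $\theta_b>b$ with $\theta_ah'(\xi)+\theta_bh'(-\xi)<1$. Let $L$ and $U$ be the minimum and the maximum of two physical solutions. Given $\veps\in(0,\frac14)$, take $T$ so small that $(\xi-\veps)\rt\le L\le U\le(\xi+\veps)\rt$ on $[0,T]$, and that Lemma \ref{lem:dom} applies to both phases. Let $d:=\sup_{0<t\le T}(U_t-L_t)/\sqrt t$, and note that $d\le2\veps\le\sqrt\veps$. For $t\le T$,
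\[
U_t-L_t\le\Gamma(U)_t-\Gamma(L)_t\le\theta_a\big(\Psi_t(U)-\Psi_t(L)\big)+\theta_b\big(\Psi_t(-L)-\Psi_t(-U)\big).
\]
By the monotonicity and convexity of $\Psi_t$,
\[
\Psi_t(U)-\Psi_t(L)\le\frac d{\sqrt\veps}\big(\Psi_t(L+\sqrt\veps\,\rt)-\Psi_t(L)\big)\le d\sqrt t\;\frac{h(\xi+\veps+\sqrt\veps)-h(\xi-\veps)}{\sqrt\veps}.
\]
The last quotient tends to $h'(\xi)$ as $\veps\downarrow0$. The second difference obeys the same bound with $-\xi$ in place of $\xi$. Hence $d\le(\theta_ah'(\xi)+\theta_bh'(-\xi)+o(1))\,d$, and $d=0$ when $\veps$ is small.

\medskip

\noindent\textbf{Proof of (iii).} Let $\Theta(\xi)=0$. We insert $h'(\xi)=h(\xi)(h(\xi)-\xi)$ into $\Theta'(\xi)=ah'(\xi)+bh'(-\xi)-1$, and eliminate either $b$ or $a$. This gives
\[
\frac{\Theta'(\xi)}{h(\xi)+h(-\xi)}=h(\xi)\big(a-\ell(\xi)\big)=h(-\xi)\big(b-\ell(-\xi)\big).
\]
So $\Theta'(\xi)=0$ only if $(a,b)=(\ell(\xi),\ell(-\xi))$. If $a=b$, then $\xi=0$ is a zero, and $\Theta'(0)>0$ exactly when $a>\ell(0)=\pi/4$. It remains to show that $\ell\ge\ell(0)$.

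Differentiation shows that $(\log\ell)'$ has the sign of the odd function
\[
N(\xi):=\xi(2+\xi^2)\Phi(\xi)\Phi(-\xi)-(1+\xi^2)\varphi(\xi)(2\Phi(\xi)-1)-\xi\varphi(\xi)^2.
\]
For $\xi>0$,
\[
\Big(\frac{N(\xi)}{\xi(2+\xi^2)}\Big)'=-\frac{\varphi(\xi)\,n(\xi)}{\xi^2(2+\xi^2)^2},\qquad n(\xi):=(\xi^2-2)(2\Phi(\xi)-1)+4\xi\varphi(\xi).
\]
We have $n(0)=0$ and $n'(\xi)=2\xi(2\Phi(\xi)-1-\xi\varphi(\xi))>0$. Thus $N(\xi)/(\xi(2+\xi^2))$ decreases on $(0,\infty)$ to its limit $0$. It follows that $N>0$ on $(0,\infty)$, and $\ell$ attains its minimum at $0$. \qed

\section{Consequences for the Particle Systems and Open Questions}\label{sec:conc}

Under the hypotheses of their existence theorem, Baker and Shkolnikov show that the empirical measures of their finite particle systems are tight, and that every limit point is concentrated on the laws of physical solutions \cite[Theorems 3.3 and 4.1]{BS}. Whenever Theorem \ref{thm:main}(iii) or Theorem \ref{thm:phase}(ii) also applies, the whole sequence therefore converges in probability to a deterministic limit. This covers every two-region model in which the firms of one region start at a positive distance from default, including the example in \cite[Subsection 2.1]{BS}. For $\beta=0$ and $\E[X_{0-}]<\infty$, the convergence of the particle system in \cite[Theorem 6.6]{CRS} was conditional on the uniqueness of the physical solution. It now holds without that hypothesis.

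\medskip

The opposite regime already occurs for two identical regions. Let $\alpha=\beta=1$, and let $X_{0-}$ and $-Y_{0-}$ be uniform on $[0,\lambda]$. For $\lambda>4/\pi$, the symmetric solution $\Lambda\equiv0$ is the only physical one. For $1<\lambda<4/\pi$, the proof of Theorem \ref{thm:phase}(i) gives two more, each favoring one of the regions at small times. All of them are continuous, since the densities stay below $1$.

\medskip

We leave two questions open. First, Theorem \ref{thm:phase} does not decide every point of the curve $\{(\ell(\xi),\ell(-\xi))\}$, where we expect the answer to depend on finer properties of the data. Second, our constant $\veps_0$ is not explicit. Theorem \ref{thm:phase} shows that it cannot exceed $\pi/4$, and that $\pi/4$ is the correct value for densities with finite limits at the interface. We have not proved that $\pi/4$ remains correct for oscillating data.

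\end{document}
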